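\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=false]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Axisymmetrization of Oseen vortices]{Axisymmetrization of Oseen vortices at amplitudes independent of the Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

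\begin{abstract}
We study planar Navier--Stokes flows with nonnegative vorticity at large circulation Reynolds number $\alpha$. We prove that a perturbation of the Oseen vortex of small relative size $\e$ follows the radial heat flow, up to an error $o(\e)$, at all positive diffusive times. No relation between $\e$ and $\alpha$ is required, and no regularity beyond finite entropy. The nonradial part stays comparable to $\e$ during at most $O(\alpha^{1/3}+\e^{4/3}\alpha)$ turnover times.
\end{abstract}
\keywords{Oseen vortex, axisymmetrization, relative entropy, multiplier method}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{The origin of the problem}

A vortex in a slightly viscous planar fluid is observed to become circular long before it has had time to spread. Its vorticity obeys
\begin{equation}\label{eq.NS}
\p_t\omega+(K_{BS}*\omega)\cdot\nabla\omega=\nu\Delta\omega,\qquad K_{BS}(x)=\frac{x^\perp}{2\pi|x|^2},\quad x\in\R^2,
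\end{equation}
an equation which is globally well-posed in $L^1(\R^2)$ \cite{BA}. Let $\Gamma=\int\omega\,dx>0$, let $\alpha=\Gamma/\nu$ be the circulation Reynolds number, and fix a length $R_0$. Writing
$$\omega(x,t)=\frac{\Gamma}{R_0^2+\nu t}\,f\Big(\frac{x}{\sqrt{R_0^2+\nu t}},\tau\Big),\qquad \tau=\log\Big(1+\frac{\nu t}{R_0^2}\Big),$$
we obtain $\int f\,dx=1$ and
\begin{equation}\label{eq.f}
\p_\tau f+\alpha\, v\cdot\nabla f+\cL f=0,\qquad v=K_{BS}*f,\qquad \cL f=-\dv\Big(\nabla f+\frac x2f\Big).
\end{equation}
The diffusive time $\tau$ corresponds to $\alpha(e^\tau-1)$ turnover times $R_0^2/\Gamma$. The \emph{Oseen vortex} is the equilibrium
$$G(x)=\frac1{4\pi}e^{-|x|^2/4},\qquad v^G=K_{BS}*G.$$
T.~Gallay and C.~E.~Wayne \cite{GW} proved that it attracts all solutions. Their theorem does not distinguish the radial part of the flow from the rest.

That distinction appears in the linearized operator $\cL+\alpha\Lambda$, where
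$$\Lambda w=v^G\cdot\nabla w+(K_{BS}*w)\cdot\nabla G.$$
On $Y=L^2(\R^2;G^{-1}dx)$, the operator $\cL$ is self-adjoint and nonnegative, and $\Lambda$ is skew-adjoint. W.~Deng \cite{D} showed that the resolvent is $O(\alpha^{-1/3})$ on the imaginary axis, for angular modes $|k|\geq k_0$. T.~Li, D.~Wei and Z.~Zhang \cite{LWZ} extended this bound to all of $(\ker\Lambda)^\perp$ and proved that it is sharp. Gallay \cite{Ga} then drew the nonlinear consequence. Let $Y_1$ be the set of $w\in Y$ with $\int w\,dx=0$ and $\int xw\,dx=0$. If $f_0-G\in Y_1$ and
\begin{equation}\label{eq.gallay}
\|f_0-G\|_Y\leq c\,\alpha^{-5/6}/\log\alpha,
\end{equation}
then the nonradial part of $f$ decays like $\exp(-c\,\alpha^{1/3}\tau/\log\alpha)$.

Two gaps separate this theorem from the phenomenon it is meant to explain. First, the perturbations allowed by \eqref{eq.gallay} vanish as $\alpha\to\infty$, whereas the shape of an actual vortex is not tied to the viscosity. Second, the theorem gives a relaxation time of about $\alpha^{2/3}$ turnover times, whereas the physical prediction is $\alpha^{1/3}$ \cite{BL}.

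\subsection{About stability thresholds}

Conditions like \eqref{eq.gallay} are the rule in the theory of enhanced dissipation. For the Couette flow, perturbations of size $\nu^{1/3}$ are allowed in high Sobolev norms \cite{MZ}, and for vorticity near $L^2$ the size $\nu^{1/2}$ is optimal \cite{LMZ}. Amplitudes independent of $\nu$ are allowed in Gevrey classes \cite{BMV}, through nonlinear inviscid damping. For the Gaussian vortex, linear inviscid damping was established in \cite{BCV,IJ}. There are real obstacles at finite amplitude. Cat's-eye flows prevent damping near Couette flow at low regularity \cite{LZ}, and long-lived tripoles appear in simulations of perturbed Gaussian vortices \cite{RLB}.

A different approach shows that a flow without discrete spectrum must spend most of its time at small scales, where it dissipates quickly. It was developed in \cite{CKRZ} for passive scalars and in \cite{LX} for perturbations of size $O(\nu)$ of Kolmogorov flows. Sign conditions on the vorticity have also been used recently to obtain inviscid damping near Couette flow without regularity \cite{GL}.

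In the present paper we show that, for vortices of one sign, relaxation to axisymmetry needs no condition linking the amplitude to the Reynolds number. The amplitude only affects the time that relaxation takes. We know of no earlier theorem of this kind for the Oseen vortex.

\section{Statement of the results}

\subsection{The theorems}

We denote by $\bar f$ the average of $f$ on circles centred at the origin, and we set $f_\perp=f-\bar f$.

\begin{defi}
A function $f_0\geq0$ is \emph{admissible} if
$$\int f_0\,dx=1,\qquad H(f_0):=\int f_0\log\frac{f_0}{G}\,dx<\infty,\qquad \int xf_0\,dx=0.$$
For such a function and for $\alpha>0$, we denote by $f(\tau)$ the solution of \eqref{eq.f} with data $f_0$, and we put
$$H_0=H(f_0),\qquad \mu=\alpha^{-1}+H_0.$$
\end{defi}

The last condition only fixes the origin. The amplitude of the perturbation is $H_0^{1/2}$. Indeed $H_0\leq\|f_0-G\|_Y^2$, and the two sides are comparable when $|f_0-G|\leq G$. Examples are Gaussian vortices of elliptical shape, and $G+\e\varphi$ with $\varphi\in Y_1$ bounded and compactly supported and $\e$ small.

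\begin{thm}\label{thm.all}
For every $\eta>0$ there is $\mu_0>0$ such that, for all $\alpha>0$ and all admissible $f_0$ with $\mu\leq\mu_0$,
\begin{equation}\label{est.all}
\sup_{\tau\geq\eta}\big\|f(\tau)-e^{-\tau\cL}\bar f_0\big\|_{L^1}\leq\eta\,H_0^{1/2}.
\end{equation}
\end{thm}

Thus the nonradial part of the data is forgotten, to leading order, after an arbitrarily small fraction of the diffusive time. One may fix a small perturbation and then let $\alpha\to\infty$. The second theorem is quantitative and has no smallness assumption.

\begin{thm}\label{thm.int}
There is an absolute constant $C$ such that, for all $\alpha>0$ and all admissible $f_0$,
\begin{align}
\label{est.vort}\int_0^\infty\big\||x|f_\perp(\tau)\big\|_{L^1}^2\,d\tau&\leq CH_0\,\big(\alpha^{-1}+H_0\big)^{2/3},\\
\label{est.vel}\int_0^\infty\sup_{r>0}\Big(\min(1,r^2)\int_0^{2\pi}|x\cdot v|^2\,d\theta\Big)d\tau&\leq CH_0\,\big(\alpha^{-1}+H_0\big),
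\end{align}
where $x=(r\cos\theta,r\sin\theta)$. The weight $|x|$ in \eqref{est.vort} can be removed at the cost of a factor $\log(2+\mu^{-1})$.
\end{thm}

Estimate \eqref{est.vel} is a nonlinear inviscid damping estimate: it says that the streamlines become circular. Estimate \eqref{est.vort} gives the relaxation time.

\begin{coro}\label{cor.time}
Let $\e,\eta\in(0,1]$ and $H_0\leq\e^2$. The total time during which $\||x|f_\perp\|_{L^1}\geq\eta\e$ is at most
$$C\eta^{-4}\big(\alpha^{1/3}+\e^{4/3}\alpha\big)\quad\text{turnover times.}$$
\end{coro}

Indeed, by \eqref{est.vort} these times $\tau$ form a set of measure at most $C\eta^{-2}(\alpha^{-1}+\e^2)^{2/3}$. Moreover $\int|x|^2f\,dx\leq C$, so \eqref{eq.ent} and \eqref{ap.h} below give $\||x|f_\perp\|_{L^1}\leq C\e e^{-\tau/2}$. Hence $e^\tau\leq C\eta^{-2}$ on this set, and the corollary follows by integrating $\alpha e^\tau d\tau$.

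For $\e\leq\alpha^{-1/2}$ this is the time $\alpha^{1/3}$ predicted in \cite{BL}. Neither of the two terms can be dropped.

\begin{prop}\label{prop.opt}
{\rm(1)} There is $c>0$ such that, for every large $\alpha$, there are admissible data with $H_0>0$ arbitrarily small for which the left side of \eqref{est.vort} is at least $cH_0\alpha^{-2/3}$.

{\rm(2)} For every $\e>0$ there are a smooth admissible $f_0$ with $H_0\leq\e^2$ and a constant $c>0$ such that the left sides of \eqref{est.vort} and \eqref{est.vel} are at least $c\alpha^{-1/2}$ for all large $\alpha$.
\end{prop}

\subsection{Comments}

\subsubsection{What is not proved}
The sign of the vorticity is essential to our argument. We do not obtain exponential decay at an enhanced rate, so our theorems do not contain that of \cite{Ga}, which also allows changes of sign. We give no formula for $\mu_0(\eta)$, and we do not prove that the powers of $H_0$ in Theorem \ref{thm.int} are optimal. Heuristically the power in \eqref{est.vel} is the right one. A cat's eye of width $\delta$ has entropy $\delta^3$, radial velocity $\delta^2$ and lifetime $\delta^2$, so it contributes $\delta^6=H_0^2$.

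\subsubsection{A renormalized fluctuation}
The entropy decreases for every $\alpha$ \cite{GW}, but it does not control $f-G$ in $Y$. We replace $f-G$ by $2G(f-G)/(f+G)$, which lies in $Y$ and solves the linearized equation up to controlled terms. This device comes from the theory of hydrodynamic limits \cite{BGL,GSR}.

\subsubsection{Multiplier method}
No viscous resolvent estimate is used. After a Fourier transform in time, we invert the inviscid operator at distance $\delta\simeq\mu^{1/3}$ from its spectrum. Inside the critical layer, of width $\delta$, the solution is controlled by the entropy dissipation. Outside it, both the viscosity and the nonlinearity are perturbations. The nonlocal term, which forced $|k|\geq k_0$ in \cite{D}, is handled for $|k|\geq2$ by Howard's substitution \cite{Ho} and a bound for the stream function at the critical point, in the spirit of \cite{WZZ}. For $|k|=1$ we use the wave operator of \cite{LWZ}.

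\subsubsection{From most times to all times}
Theorem \ref{thm.int} leaves room for short nonradial bursts. To exclude them we use Arnold's energy--Casimir functional, whose second variation at $G$ was studied by Gallay and V.~\v Sver\'ak \cite{GS}. The radial part of the limit is identified by means of the Casimir integrals, on which the large transport term has no effect.

\section{The proof}

We write $a\lesssim b$ for $a\leq Cb$ with an absolute constant, and $\jr=(1+r^2)^{1/2}$. The symbol $\|\cdot\|$ is the norm of $L^2(\R^2)$ or of $L^2(\R_+;rdr)$. We fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. As in \cite{D}, let
$$\sigma(r)=\frac{1-e^{-r^2/4}}{r^2/4},\qquad g(r)=e^{-r^2/8},\qquad\text{so that}\quad G=\frac{g^2}{4\pi},\quad v^G=\frac{\sigma\,x^\perp}{8\pi}.$$
The properties of $\sigma$ that we use are listed in Section \ref{sec.sigma}.

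\subsection{First reductions}

\subsubsection{The entropy}
Truncate $f_0/G$ from above and from below, regularize it, and then normalize and translate the resulting density. This approximates any admissible $f_0$ in $L^1$, with convergence of $H$, by admissible Schwartz functions that are bounded below by a Gaussian. Both theorems pass to this limit, by continuity of the flow in $L^1$ and Fatou's lemma. We therefore consider only such data. The solution then keeps these properties on bounded time intervals, which justifies the computations below. We may assume that $\e:=H_0^{1/2}>0$.

Put $p=f/G$, $H=H(f(\tau))$ and $I=\int f|\nabla\log p|^2dx$. The solution stays admissible. The entropy identity and the logarithmic Sobolev inequality \cite{GW} give
\begin{equation}\label{eq.ent}
\frac{dH}{d\tau}=-I,\qquad H\leq I,\qquad\text{hence}\qquad H\leq\e^2e^{-\tau},\quad\int_0^\infty I\,d\tau\leq\e^2.
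\end{equation}
Let $h=\sqrt f-\sqrt G$. We have $(\sqrt p-1)^2\leq p\log p-p+1$ and
$$\frac I4=\Big\|\nabla h+\frac x4h\Big\|^2=\|\nabla h\|^2+\frac1{16}\|xh\|^2-\frac12\|h\|^2.$$
Therefore
\begin{equation}\label{ap.h}
\|h\|^2\leq\min(H,2),\qquad\|\nabla h\|^2+\|\jx h\|^2\lesssim I.
\end{equation}

\subsubsection{Renormalization}
Define
$$b=2\,\frac{p-1}{p+1},\qquad w=Gb,\qquad R=f-G-w=\frac{(f-G)^2}{f+G},\qquad u=v-v^G.$$

\begin{lem}\label{lem.apriori}
At each time $|w|\leq2G$, and
\begin{gather}
\label{ap.w}\|g^{-1}w\|\lesssim\|h\|,\qquad\|g^{-1}\nabla w\|+\|g\nabla b\|\lesssim I^{1/2},\\
\label{ap.R}\|\jx R\|_{L^1}+\|K_{BS}*R\|_{L^4}+\int_0^\infty\|R\|_{L^2_\theta}\,rdr\lesssim\|h\|\,I^{1/2}.
\end{gather}
\end{lem}

\begin{proof}
We have $|b|\leq2$, $|b|\lesssim|\sqrt p-1|$ and $|\nabla b|\lesssim|\nabla\sqrt p|$. With \eqref{ap.h}, this gives \eqref{ap.w}. Next, $0\leq R\leq2h^2$, which bounds the first term of \eqref{ap.R}. For the second,
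$$\|K_{BS}*R\|_{L^4}\lesssim\|h\|_{L^{8/3}}^2\lesssim\|h\|^{3/2}\|\nabla h\|^{1/2}.$$
For the third, we use the inequality
$$\|h\|_{L^4_\theta}^2\lesssim\|h\|_{L^2_\theta}^2+\|h\|_{L^2_\theta}^{3/2}\,\|r\nabla h\|_{L^2_\theta}^{1/2}$$
on each circle. By H\"older's inequality the integral of the right side is at most $\|h\|^2+\|h\|\,\|xh\|^{1/2}\|\nabla h\|^{1/2}$.
\end{proof}

Equation \eqref{eq.f} reads $\p_\tau p+\alpha v\cdot\nabla p-\frac\alpha2(x\cdot u)p=G^{-1}\dv(G\nabla p)$. As a function of $p$, the quantity $b$ satisfies $pb'=1-b^2/4$ and $b''=-8(1+p)^{-3}$. Let $\beta=\alpha/8\pi$. Until the end of Section \ref{sec.endint} we use the time $t=\beta\tau$. The chain rule gives
\begin{equation}\label{eq.w}
\p_tw+\sigma\p_\theta w-g^2\,x\cdot u=\dv\Phi+Q+S,
\end{equation}
where
$$\Phi=\beta^{-1}G\nabla b-8\pi wu,\qquad Q=-4\pi\Big(1+\frac b4\Big)w\,x\cdot u,\qquad S=\frac{8G|\nabla p|^2}{\beta(1+p)^3}.$$
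Since $\|S\|_{L^1}\leq8\beta^{-1}I$, the function $S_*(r)=\int_0^\infty\bar S(r,t)\,dt$ satisfies
\begin{equation}\label{ap.S}
\int_0^\infty S_*\,rdr\lesssim\e^2.
\end{equation}

\subsubsection{The parameters}
Let $\kappa\in(0,1)$ be a small absolute constant, to be fixed in Section \ref{sec.endint}. Until then, implicit constants do not depend on it. Put
$$\delta=\min\big(1,(\beta^{-1}+\kappa^{-2}\e^2)^{1/3}\big),\qquad N=\beta^{1/2}\e.$$
Then $\int_0^\infty I\,dt\leq N^2$ and $\|h\|\lesssim\delta^{3/2}$. If $\delta<1$, we also have
\begin{equation}\label{eq.param}
\beta^{-1}\leq\delta^3,\qquad\e\leq\kappa\delta^{3/2},\qquad\e\leq\delta^{3/2}N.
\end{equation}
The differential rotation degenerates at the origin. To account for this we use the weights
$$m(r)=\min\big(1,\max(r,\sqrt\delta)\big),\qquad\varrho=m\jr^4.$$

\subsubsection{Polar coordinates}
A subscript $k$ denotes the $k$-th Fourier coefficient in $\theta$. As all functions are real, we only consider $k\geq1$. The inverse of $-\Delta_k=-\p_r^2-r^{-1}\p_r+k^2r^{-2}$ is
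$$\cK_kF(r)=\frac1{2k}\int_0^\infty\min\Big(\frac ry,\frac yr\Big)^kF(y)\,ydy.$$
Let $\psi_k=-\cK_kw_k$ and $\phi_k=-\cK_kR_k$. Then $(x\cdot u)_k=-ik(\psi_k+\phi_k)$. Let $\Phi^r,\Phi^\theta$ be the polar components of $\Phi$. We take the Fourier transform $\hat w=\int_0^\infty e^{i\lambda t}w\,dt$ in \eqref{eq.w}, and we write $\lambda=ka$. For almost every $a\in\R$,
\begin{equation}\label{eq.hat}
(\sigma-a)\hat w_k+g^2\hat\psi_k=-g^2\hat\phi_k+\frac{\hat\Phi^\theta_k}r+\frac1{ik}\Big(\frac{(r\hat\Phi^r_k)'}r+\hat Q_k+\hat S_k+w_k(0)\Big),
\end{equation}
where $w_k(0)$ is the initial value and $|\hat S_k|\leq S_*$.

With $s=\log r$, define
$$\|\zeta\|_{(k)}^2=\|\zeta'\|^2+k^2\Big\|\frac\zeta r\Big\|^2=\int_\R\big(|\p_s\zeta|^2+k^2|\zeta|^2\big)ds,\qquad \|F\|_{(k)'}=\sup_{\|\zeta\|_{(k)}\leq1}\Big|\int F\zeta\,rdr\Big|,$$
and $D_k(w)^2=\|g^{-1}w'\|^2+k^2\|g^{-1}w/r\|^2$. We have
\begin{equation}\label{eq.sup}
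\sup|\zeta|\leq k^{-1/2}\|\zeta\|_{(k)},\qquad\|\cK_kF\|_{(k)}=\|F\|_{(k)'}.
\end{equation}
Multiplication by a function $\varpi$ with $|\varpi|+|r\varpi'|\lesssim1$ is bounded for both norms, uniformly in $k$. By \eqref{eq.sup}, $k^{1/2}\|\phi_k\|_{(k)}\leq\int|R_k|\,rdr$. Minkowski's inequality and Lemma \ref{lem.apriori} then give
\begin{equation}\label{ap.modes}
\sum_k\int_0^\infty D_k(w_k)^2dt\lesssim N^2,\qquad\sum_k\int_0^\infty k\|\phi_k\|_{(k)}^2dt\lesssim\delta^3N^2.
\end{equation}

\subsection{The inviscid operator}

In this section $c=a+i\delta$ with $a\in\R$. The letter $w$ denotes any function of $r$ with $D_k(w)<\infty$, and
$$\psi=-\cK_kw,\qquad F_c=(\sigma-c)w+g^2\psi.$$

\subsubsection{The modes $k\geq2$}
Let $\rho=|1-c|^{1/2}\geq\sqrt\delta$ and $m_c=\min(1,\max(r,\rho))\geq m$.

\begin{prop}\label{prop.lap}
For $k\geq2$, we have $\|m_c\psi\|_{(k)}\lesssim\|m_cF_c/(\sigma-c)\|_{(k)'}$.
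\end{prop}

\begin{proof}
Put $V=r^2g^2/(\sigma-c)$ and $F=-F_c/(\sigma-c)$. Then
\begin{equation}\label{eq.ray}
-\p_s^2\psi+k^2\psi-V\psi=r^2F.
\end{equation}
Consider $q_k(\psi)=\|\psi\|_{(k)}^2-\int V|\psi|^2ds$. We first claim that, for all $\psi\in H^1(\R;ds)$,
\begin{equation}\label{eq.claim}
\|\psi\|_{(1)}^2\lesssim J:=\max(\Re q_2(\psi),0)+|\Im q_2(\psi)|.
\end{equation}
Note that
$$\Re V=\frac{r^2g^2(\sigma-a)}{|\sigma-c|^2},\qquad\Im V=\frac{r^2g^2\delta}{|\sigma-c|^2}.$$
We distinguish three cases, which involve a small constant $a_0>0$ and a large constant $K\geq1$, chosen in this order.

\emph{Case 1: $a\leq a_0$.} By \eqref{cauchy.1}, there is $r_0$ such that the contribution of $(1-\chi(r/r_0))V$ to $q_2$ is at most $\frac1{16}\|\psi\|_{(2)}^2$. Take $a_0=\sigma(2r_0)/16$. For $r\leq2r_0$, \eqref{sigma.2} gives $\Re V\leq r^2g^2/(\sigma-a)\leq7/2$. Since $\int|\psi|^2ds\leq\frac14\|\psi\|_{(2)}^2$, we get $\Re q_2\geq\frac1{16}\|\psi\|_{(2)}^2$.

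\emph{Case 2: $a\geq1-K\delta$.} Here $\Re V\leq K\Im V$, so that $\|\psi\|_{(2)}^2\leq\Re q_2+K|\Im q_2|$.

\emph{Case 3: $a_0<a<1-K\delta$.} Write $a=\sigma(r_c)$ and $s_c=\log r_c$. Then $8K\delta\leq r_c^2\lesssim1$. Let $l=\delta/r_c^2\leq1/K$. On $[s_c-l,s_c]$ we have $|\sigma-c|\lesssim\delta$, hence $\Im V\gtrsim1/l$. It follows that
\begin{equation}\label{eq.crit}
|\psi(s_c)|^2\lesssim\frac1l\int_{s_c-l}^{s_c}|\psi|^2ds+l\int|\p_s\psi|^2ds\lesssim J+K^{-1}\|\psi\|_{(1)}^2.
\end{equation}
Let $\psi_1=\psi-\psi(s_c)e^{-|s-s_c|}$, which vanishes at $s_c$. On $(-\infty,s_c)$ the function $\varphi=r(\sigma-a)$ is positive. By \eqref{sigma.1} it solves $-\p_s^2\varphi+\varphi=r^2g^2(\sigma-a)^{-1}\varphi$. The substitution $\psi_1=\varphi\xi$, made first for test functions, therefore gives
$$\int_{-\infty}^{s_c}\frac{r^2g^2}{\sigma-a}|\psi_1|^2ds\leq\int_{-\infty}^{s_c}\big(|\p_s\psi_1|^2+|\psi_1|^2\big)ds.$$
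Now $\Re V\leq r^2g^2/(\sigma-a)$ for $s<s_c$, and $\Re V\leq0$ for $s>s_c$. Hence $\Re q_2(\psi_1)\geq3\int|\psi_1|^2ds$. The form $q_2$ is bounded on $H^1$ uniformly in $c$, by \eqref{cauchy.1}. Thus
$$\int|\psi|^2ds\lesssim J+|\psi(s_c)|\,\|\psi\|_{(1)}.$$
On the other hand, \eqref{cauchy.2} gives $\|\psi\|_{(1)}^2\lesssim J+\int|\psi|^2ds$. Therefore $\|\psi\|_{(1)}^2\lesssim J+|\psi(s_c)|^2$, with a constant independent of $K$. For $K$ large, \eqref{eq.crit} yields \eqref{eq.claim}.

For $k\geq2$ we have $J\leq2|q_k(\psi)|$. So \eqref{eq.claim} and \eqref{cauchy.1} give $\|\psi\|_{(k)}^2\lesssim|q_k(\psi)|$, and by \eqref{eq.ray},
\begin{equation}\label{eq.unw}
\|\psi\|_{(k)}\lesssim\|F\|_{(k)'}.
\end{equation}
This proves the proposition when $\rho\geq1/2$. When $\rho<1/2$, \eqref{sigma.2} shows that $\Re V\leq0$ for $r\geq4\rho$. We multiply \eqref{eq.ray} by $m_c^2\bar\psi$ and take the real part. Using $|\p_sm_c|\leq m_c$, $k\geq2$ and \eqref{cauchy.1}, we get
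\begin{align*}
\frac34\|m_c\psi\|_{(k)}^2&\leq\|m_cF\|_{(k)'}\|m_c\psi\|_{(k)}+\Re\int\chi\Big(\frac r{4\rho}\Big)^2Vm_c^2|\psi|^2ds\\
&\leq\|m_cF\|_{(k)'}\|m_c\psi\|_{(k)}+C\rho^2\|\psi\|_{(k)}^2.
\end{align*}
Finally $\rho\|\psi\|_{(k)}\lesssim\rho\|F\|_{(k)'}\lesssim\|m_cF\|_{(k)'}$, by \eqref{eq.unw} and because $\rho/m_c$ is a bounded multiplier.
\end{proof}

\subsubsection{The mode $k=1$}
Following \cite{LWZ}, define
$$Tw=w+\frac{g^2}{r^2\sigma'}\int_0^ry^2w\,dy,\qquad\ell(w)=\int_0^\infty y^2w\,dy.$$

\begin{lem}\label{lem.one}
For $k=1$ we have $TF_c=(\sigma-c)Tw$ and
\begin{equation}\label{eq.one}
\sup m|\psi|\lesssim|\ell(w)|+\|m\jr^2Tw\|_{(1)'}.
\end{equation}
The operator $T$ is bounded for the norms $\|g^{-1/2}\cdot\|$ and $\|\varrho\,\cdot\|$. Moreover:
\begin{enumerate}
\item[(i)] $T(g^2\phi)=g^{3/2}\phi^\sharp$, with $\|\phi^\sharp\|_{(1)}\lesssim\|\phi\|_{(1)}$;
\item[(ii)] if $F=(r\Phi^r)'/(ir)+\Phi^\theta/r$, then $\|g^{-1/2}r(TF-F)\|\lesssim\|\Phi^r\|+\|\Phi^\theta\|$;
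\item[(iii)] there is a function $S_*^\sharp$ with $\int S_*^\sharp\,rdr\lesssim\int S_*\,rdr$, such that $|F|\leq S_*$ implies $|TF|\leq S_*^\sharp$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z(r)=\int_0^ry^2w\,dy$, so that $(\psi/r)'=Z/r^3$. Differentiating and using \eqref{sigma.1}, we check that
$$\int_0^ry^2F_c\,dy=(\sigma-c)Z-r^2\sigma'\psi,\qquad\Big(\frac Z{r^3\sigma'}\Big)'=\frac{Tw}{r\sigma'}.$$
The first identity gives $TF_c=(\sigma-c)Tw$. With the second, an integration by parts in $\psi/r=-\int_r^\infty\sigma'\cdot Z/(y^3\sigma')\,dy$ gives
$$\psi(r)=-\frac{\ell(w)}8\,r\sigma(r)+\int_r^\infty n_r(y)\,Tw(y)\,ydy,\qquad n_r(y)=\frac{r(\sigma(y)-\sigma(r))}{y^2\sigma'(y)}.$$
We have $n_r(r)=0$ and $|n_r|+|yn_r'|\lesssim(r/y)\langle y\rangle^2$ for $y>r$. As $m$ is nondecreasing, the function $y\mapsto{\bf1}_{y>r}\,m(r)n_r(y)/(m(y)\langle y\rangle^2)$ has norm $\|\cdot\|_{(1)}$ bounded uniformly in $r$. This proves \eqref{eq.one}.

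For the other assertions, write
$$(TF-F)(r)=\frac{rg^2}{\sigma'}\int_0^1y^2F(yr)\,dy,\qquad\Big|\frac r{\sigma'}\Big|\lesssim\jr^4.$$
The dilation $F\mapsto F(y\,\cdot)$ has norm $y^{-1}$ for $\|\cdot\|$, and norm $1$ for $\|\cdot\|_{(1)}$. It has norm at most $y^{-2}$ for $\|m\,\cdot\|$ and on $L^1(rdr)$. Minkowski's inequality gives the boundedness of $T$, and also (i) and (iii). It gives (ii) as well, since in that case
$$r(TF-F)=\frac{rg^2}{\sigma'}\Big(-i\Phi^r(r)+\int_0^1y\,(i\Phi^r+\Phi^\theta)(yr)\,dy\Big).\qedhere$$
\end{proof}

We can now define Hilbertian seminorms, independent of $a$, by
$$[w]_k=k^{1/2}\|m\cK_kw\|_{(k)}\quad(k\geq2),\qquad[w]_1^2=|\ell(w)|^2+\|m\jr^2Tw\|_{(1)'}^2.$$
From \eqref{eq.sup}, Lemma \ref{lem.one} and the bound $\|F\|_{(k)'}\leq k^{-1}\|rF\|$, we get
\begin{equation}\label{eq.br}
k\sup m|\cK_kw|\lesssim[w]_k\lesssim k^{-3/2}D_k(w),\qquad k\geq1.
\end{equation}

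\subsection{Space-time estimates}

We return to the solution $w$ of \eqref{eq.w}, and we set
$$A^2=\sum_k\int_0^\infty\|\varrho w_k\|^2dt,\qquad U^2=\sum_k\int_0^\infty[w_k]_k^2\,dt,\qquad B=A+\delta N.$$
By \eqref{ap.modes} and \eqref{eq.br}, we have $A+U\lesssim N$. Our aim is to improve this to $A\lesssim\delta N$ and $U\lesssim\delta^{3/2}N$. In this section we assume that $\delta<1$.

\subsubsection{The source terms}
For each mode, let
$$p_1=\|g^{-1/2}\Phi^r_k\|+\|g^{-1/2}\Phi^\theta_k\|,\qquad p_2=\|mrg^{-1/2}\Phi^r_k\|+\|mg^{-1/2}Q_k\|.$$
Put $P_1^2=\sum_k\int p_1^2\,dt$ and $P_2^2=\sup_k\int p_2^2\,dt$.

\begin{lem}\label{lem.source}
We have $P_1\lesssim\delta(\delta NB)^{1/2}$ and $P_2\lesssim\delta^3N+\kappa\delta^{3/2}U$.
\end{lem}

\begin{proof}
The viscous flux contributes $O(\beta^{-1}N)=O(\delta^3N)$ to both quantities. Split $u=u^R+u^\perp+\bar u$ into the velocities generated by $R$, $w_\perp$ and $\bar w$. We have $\|g^{-1/2}w\|_{L^4}\lesssim\e^{1/2}$, because $w$ is bounded. So \eqref{ap.R} gives
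$$\|g^{-1/2}wu^R\|\lesssim\e^{3/2}I^{1/2}.$$
By Agmon's inequality and the bound $\|u^\perp\|\leq\|rw_\perp\|$,
$$\|g^{-1/2}wu^\perp\|\lesssim\e\|u^\perp\|_{L^\infty}\lesssim\e\|rw_\perp\|^{1/2}\|\nabla w\|^{1/2}.$$
The part of $w\bar u$ with nonzero modes is $w_\perp\bar u$. We have $|\bar u|\lesssim\|w\|\lesssim\e$, and
$$\|g^{-1/2}w_\perp\|^2\leq\|rw_\perp\|\,\|g^{-1}w_\perp/r\|\leq\|rw_\perp\|\,\|g^{-1}\nabla w\|.$$
Integrating in time, we get $P_1\lesssim\delta^3N+\e^{3/2}N+\e(AN)^{1/2}$. The first bound follows from \eqref{eq.param}.

On each circle, the $k$-th coefficients of $Q$ and of $w\,x\cdot u$ are bounded by $C\|x\cdot u\|_{L^2_\theta}\|w\|_{L^2_\theta}$. By \eqref{eq.sup} and \eqref{eq.br},
\begin{equation}\label{eq.xu}
\sup_rm^2\|x\cdot u\|_{L^2_\theta}^2\lesssim\sum_k\big([w_k]_k^2+k\|\phi_k\|_{(k)}^2\big).
\end{equation}
With \eqref{ap.modes}, this gives $P_2\lesssim\delta^3N+\e(U+\delta^{3/2}N)$, and the second bound follows.
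\end{proof}

In the next two proofs we fix $k$ and $a$, and we omit the hats and the index $k$ in \eqref{eq.hat}. Accordingly $p_1,p_2$ refer to the Fourier transforms. We put
$$c=a+i\delta,\qquad X=\|\varrho w\|,\qquad D=D_k(w).$$
At the end we integrate with respect to $d\lambda=k\,da$ and use Plancherel's theorem, which applies because the norms involved are Hilbertian. Minkowski's inequality and \eqref{ap.S} show that
\begin{equation}\label{eq.Sint}
\Big(\int_\R\Big(\int\frac{S_*\,rdr}{|\sigma-c|}\Big)^2d\lambda\Big)^{1/2}\lesssim k^{1/2}\delta^{-1/2}\e^2\leq k^{1/2}\delta^{5/2}N,
\end{equation}
and the same holds for $S_*^\sharp$.

\subsubsection{The velocity}

\begin{prop}\label{prop.U}
We have $U\lesssim\delta^{1/2}B+\delta^{-1/2}P_1+\delta^{-3/2}P_2$.
\end{prop}

\begin{proof}
By \eqref{eq.br}, the modes $k>1/\delta$ contribute $O(\delta^{3/2}N)$. Let $k\leq1/\delta$. Put
$$(F^\sharp,\varpi)=(F_c,m_c)\quad\text{if }k\geq2,\qquad(F^\sharp,\varpi)=\big(TF_c,\ m\jr^2\chi(\delta^{1/4}r)\big)\quad\text{if }k=1.$$
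By Proposition \ref{prop.lap} and Lemma \ref{lem.one},
\begin{equation}\label{eq.start}
[w]_k\lesssim k^{1/2}\Big\|\frac{\varpi F^\sharp}{\sigma-c}\Big\|_{(k)'}+{\bf1}_{k=1}\big(|\ell(w)|+\delta^2D\big).
\end{equation}
Here $\delta^2D$ accounts for the part of $Tw$ in $r\geq\delta^{-1/4}$, which is small because $\|g^{-1/2}Tw\|\lesssim D$. Since $\int xw\,dx=-\int xR\,dx$, \eqref{ap.R} shows that the last two terms contribute $O(\delta^{3/2}N)$ to $U$.

By \eqref{eq.hat} and Lemma \ref{lem.one}, for every $k$ we can write
$$F^\sharp=F_0+g^{3/2}\phi^\sharp+\frac{\Phi^\sharp}r+\frac1{ik}\Big(\frac{(r\Phi^r)'}r+S^\sharp+w^\sharp\Big).$$
The term $F_0$ comes from $-i\delta w+Q/(ik)$, and
$$\|\varrho F_0\|\lesssim\delta X+k^{-1}p_2,\qquad\|\phi^\sharp\|_{(k)}\lesssim\|\phi\|_{(k)},\qquad\|g^{-1/2}\Phi^\sharp\|\lesssim p_1,\qquad|S^\sharp|\leq S_*+S_*^\sharp.$$
The function $w^\sharp$ does not depend on $a$, and $\|g^{-1/2}w^\sharp\|\lesssim\|g^{-1/2}w_k(0)\|$.

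We test $F^\sharp$ against $z=\varpi\zeta/(\sigma-c)$, where $\|\zeta\|_{(k)}\leq1$. In both cases
$$|\varpi|+|r\varpi'|\lesssim m_c\min(\jr^2,\delta^{-1/2}).$$
Since $|1-c|\leq|\sigma-c|+r^2/8$, we have $m_c^2\lesssim m^2+|\sigma-c|$. Consequently
$$\frac{m_c}{|\sigma-c|}\lesssim mE,\qquad E:=\frac1{|\sigma-c|}+\frac1{m^2}\leq\frac2\delta,\qquad\|\jr^{-2}E\|\lesssim\delta^{-1/2},$$
the last bound by \eqref{sigma.3}. It follows that
$$\Big\|\frac z\varrho\Big\|+\Big\|\frac z{r\jr^4}\Big\|\lesssim(k\delta)^{-1/2},\qquad|z'|\lesssim\frac{m\jr^2}\delta\Big(|\zeta'|+\frac{|\zeta|}r+rE|\zeta|\Big).$$
For the second norm, we use $m\leq r$ when $r\geq\sqrt\delta$. When $r\leq\sqrt\delta$, we use $mE\leq2\delta^{-1/2}$ and $\|\zeta/r\|\leq1/k$.

These bounds handle $F_0$ and $\Phi^\sharp$, and \eqref{cauchy.1} handles $\phi^\sharp$. For the radial flux, we integrate by parts and use $m\leq\sqrt{k\delta}+mr/\sqrt{k\delta}$:
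\begin{align*}
k^{-1/2}\Big|\int\Phi^rz'\,rdr\Big|&\lesssim k^{-1/2}\delta^{-1}\|m\jr^2\Phi^r\|+k^{-1}\delta^{-3/2}\|mr\jr^4\Phi^r\|\\
&\lesssim\delta^{-1/2}p_1+k^{-1}\delta^{-3/2}p_2.
\end{align*}
Altogether, the first term on the right of \eqref{eq.start} is bounded by a constant times
\begin{multline*}
\delta^{1/2}X+k^{1/2}\|\phi\|_{(k)}+\delta^{-1/2}p_1+k^{-1}\delta^{-3/2}p_2\\
+k^{-1}\delta^{-1/2}\int\frac{S_*+S_*^\sharp}{|\sigma-c|}\,rdr+k^{-1/2}\Big\|\frac{\jr^2w^\sharp}{\sigma-c}\Big\|_{(k)'}.
\end{multline*}
We square, integrate in $\lambda$ and sum over $k\leq1/\delta$. The first four terms contribute to $U$, respectively, $\delta^{1/2}A$, $\delta^{3/2}N$, $\delta^{-1/2}P_1$ and $\delta^{-3/2}P_2$. By \eqref{eq.Sint}, the fifth contributes $\delta^2(1+|\log\delta|)^{1/2}N\lesssim\delta^{3/2}N$. By \eqref{cauchy.3}, the last contributes $\e\leq\delta^{3/2}N$.
\end{proof}

\subsubsection{The vorticity}

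\begin{prop}\label{prop.A}
For every $M\geq1$, with a constant independent of $M$,
$$A^2\lesssim\Big(M\delta N+(M\delta)^{-1/2}(U+\delta^{3/2}N)+\delta^{-1}P_1+\delta^{-2}P_2\Big)B.$$
\end{prop}

\begin{proof}
We use a wider layer. Let $c_1=a+iM\delta$, and take the multiplier
$$z=\frac{\sigma-a}{|\sigma-c_1|^2}\,\varrho^2w^*,$$
where $w^*$ is the complex conjugate of $w$. Then
\begin{equation}\label{eq.X}
X^2=\int\frac{M^2\delta^2}{|\sigma-c_1|^2}\,\varrho^2|w|^2\,rdr+\int(\sigma-a)wz\,rdr.
\end{equation}
By \eqref{sigma.3}, the first integral is at most $CM\delta\sup m^2\jr^{12}|w|^2$. Since $m^2\leq mr+\delta$,
$$\sup m^2\jr^{12}|w|^2\lesssim\int\Big(m+\frac\delta r\Big)\jr^{12}|w|\Big(|w'|+\frac{|w|}r\Big)rdr\lesssim D(X+\delta D).$$
In the second integral of \eqref{eq.X} we substitute \eqref{eq.hat}. We have
$$|z|\leq\frac{\varrho^2|w|}{|\sigma-c_1|},\qquad|z'|\lesssim\frac{\varrho^2}\delta\Big(|w'|+\frac{|w|}r\Big)+\frac{r\varrho^2}{\delta^2}|w|,\qquad\sup\varrho^2|w|\lesssim k^{-1/2}D.$$
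Using $m^2\leq mr+\delta$ again, together with \eqref{sigma.3} and \eqref{eq.br}, we obtain
\begin{align*}
\Big|\int g^2(\psi+\phi)z\,rdr\Big|&\lesssim(M\delta)^{-1/2}\big([w]_k+k^{1/2}\|\phi\|_{(k)}\big)X,\\
\Big|\int\Big(\frac{\Phi^\theta}r+\frac{(r\Phi^r)'}{ikr}+\frac Q{ik}\Big)z\,rdr\Big|&\lesssim\big(\delta^{-1}p_1+k^{-1}\delta^{-2}p_2\big)(X+\delta D),\\
\frac1k\Big|\int\big(S+w_k(0)\big)z\,rdr\Big|&\lesssim k^{-3/2}D\int\frac{S_*\,rdr}{|\sigma-c|}+\frac Xk\Big\|\frac{\varrho\,w_k(0)}{\sigma-c}\Big\|.
\end{align*}
We integrate in $\lambda$, sum over $k$ and apply the Cauchy--Schwarz inequality. In the last line, \eqref{eq.Sint} and the identity $\int|\sigma-c|^{-2}da=\pi/\delta$ give the contribution
$$\delta^{5/2}N^2+\delta^{-1/2}\e A\lesssim\delta NB.$$
The other terms give the rest of the stated bound.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm.int}}\label{sec.endint}

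Suppose that $\delta<1$. Lemma \ref{lem.source} and Proposition \ref{prop.U} give $U\leq C\delta^{1/2}B+C\kappa U$. Since $U$ is finite, $U\lesssim\delta^{1/2}B$ when $\kappa$ is small. Proposition \ref{prop.A} then gives
$$B^2\leq C\big(M^{-1/2}+\kappa\big)B^2+CM(\delta N)^{1/2}B^{3/2}.$$
We fix $M$ large and $\kappa$ small, and we conclude that
\begin{equation}\label{eq.final}
A\lesssim\delta N,\qquad U\lesssim\delta^{3/2}N.
\end{equation}
When $\delta=1$, \eqref{eq.final} is the bound $A+U\lesssim N$ noted above.

Recall that $d\tau=\beta^{-1}dt$, $\beta^{-1}N^2=H_0$ and $\delta^3\simeq\min(1,\mu)$. Since $x\cdot v=x\cdot u$, estimate \eqref{est.vel} follows from \eqref{eq.xu}, \eqref{ap.modes} and \eqref{eq.final}. Next, $f_\perp=w_\perp+R_\perp$, and
$$\||x|w_\perp\|_{L^1}\lesssim\|\varrho w_\perp\|,\qquad\|w_\perp\|_{L^1}^2\lesssim(1+|\log\delta|)\|\varrho w_\perp\|^2,\qquad\|\jx R_\perp\|_{L^1}^2\lesssim\delta^3I.$$
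This gives \eqref{est.vort} and its unweighted version. \qed

\subsection{Proof of Theorem \ref{thm.all}}

We go back to the time $\tau$. Here it is convenient to write $f-G=\widetilde w+h^2$, where $\widetilde w=2\sqrt G\,h$. Note that $\|\widetilde w\|_Y=2\|h\|$.

\subsubsection{The radial part}

\begin{lem}\label{lem.rad}
Let $\varphi(x)=\varphi_0(|x|^2)$ with $\varphi_0\in C_0^\infty(\R)$. There is $C_\varphi$, independent of $\alpha$, $f_0$ and $\tau$, such that
$$\Big|\int\varphi\,\big(\widetilde w(\tau)-\widetilde w(0)\big)dx-\int_0^\tau\!\!\int\Big(\Delta\varphi-\frac x2\cdot\nabla\varphi\Big)\widetilde w\,dx\,d\tau'\Big|\leq C_\varphi\e^2.$$
\end{lem}

\begin{proof}
Write $\varphi=\Xi'(G)$, where $\Xi'\in C_0^\infty((0,\infty))$ and $\Xi(0)=0$. The function $y\mapsto\Xi(y^2)$ has a bounded second derivative, so that
$$\int\big(\Xi(f)-\Xi(G)\big)dx=\int\varphi\,\widetilde w\,dx+O(\e^2).$$
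Let $Z=\nabla h+\frac x4h$. The transport term does not change $\int\Xi(f)\,dx$, and $\nabla f+\frac x2f=2\sqrt f\,Z$. Hence
\begin{align*}
\frac d{d\tau}\int\Xi(f)\,dx&=-4\int\Xi''(f)f|Z|^2dx+\int\Xi''(f)f^{3/2}\,x\cdot Z\,dx\\
&=\int\Xi''(G)G^{3/2}\,x\cdot Z\,dx+O(I).
\end{align*}
We have used \eqref{ap.h} and the fact that $y\mapsto y^3\,\Xi''(y^2)$ is Lipschitz. The last integral equals $-\int\nabla\varphi\cdot(\nabla\widetilde w+\frac x2\widetilde w)\,dx$. We conclude by integrating by parts and using \eqref{eq.ent}.
\end{proof}

\subsubsection{Arnold's functional}
Define $\Theta$ on $(0,\infty)$ by $\Theta(G(x))=\sigma(|x|)/4\pi$, and by $\Theta(y)=1/4\pi$ for $y\geq1/4\pi$. Put
$$j=\int_G^f(f-y)\,\Theta(y)\,\frac{dy}y\geq0,\qquad\cA(f)=\int j\,dx-\frac12\|u\|^2.$$
The associated quadratic form on $Y_1$ is
$$\cQ(W)=\frac12\int\frac\sigma{g^2}W^2dx-\frac12\|K_{BS}*W\|^2.$$

\begin{lem}\label{lem.mono}
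For $0\leq\tau'\leq\tau\leq\tau'+1$, we have
$$\cA(f(\tau))\leq\cA(f(\tau'))+C\e^2\big(\sqrt{\tau-\tau'}+\e^2\big).$$
\end{lem}

\begin{proof}
The transport term contributes $\beta\int f\sigma\,x\cdot u\,dx$ to the derivative of $\int j\,dx$. It contributes the same amount to the derivative of $\frac12\|u\|^2$, so it drops out. The term $\cL f$ contributes $-\|f-G\|^2$ to the latter derivative. Moreover,
$$\nabla\int_G^f\Theta(y)\frac{dy}y=\Theta(f)\nabla\log p-\big(\Theta(f)-\Theta(G)\big)\frac x2.$$
Therefore
$$\frac{d\cA}{d\tau}=-\int f\,\Theta(f)|\nabla\log p|^2dx+\int f\big(\Theta(f)-\Theta(G)\big)\frac x2\cdot\nabla\log p\,dx+\|f-G\|^2.$$
By \eqref{theta.1}, the second integral is $O(\sqrt{HI})$. Also $\|f-G\|^2\lesssim\|h\|^2+\|h\|_{L^4}^4\lesssim H+HI$. It remains to integrate in time, using \eqref{eq.ent}.
\end{proof}

\begin{lem}\label{lem.limit}
Let $f_n$ be admissible, with $H(f_n)\leq\e_n^2\to0$. Suppose that $W_n=\widetilde w_n/\e_n$ converges weakly to $W$ in $Y$. Then $W\in Y_1$, and the following hold.
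\begin{enumerate}
\item[(a)] $\liminf\e_n^{-2}\cA(f_n)\geq\cQ(W)$.
\item[(b)] If $\limsup\e_n^{-2}\cA(f_n)\leq\cQ(W)$, then $(f_n-G)/\e_n\to W$ in $L^1$.
\item[(c)] If $I(f_n)=O(\e_n^2)$, then $\e_n^{-2}\cA(f_n)\to\cQ(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply \eqref{eq.young} with $L=4+2|\log\e_n|$. We get $\int h_n^2|\varphi|\,dx=o(\e_n)$, uniformly over any family of functions $\varphi$ for which $\int Ge^{2|\varphi|}dx$ is bounded. The choice $\varphi=\jx$ shows that $W\in Y_1$.

Onofri's inequality \cite{On} states that
$$\log\int e^\varphi d\mathsf m\leq\frac{\|\nabla\varphi\|^2}{16\pi}\quad\text{if}\quad\int\varphi\,d\mathsf m=0,\qquad d\mathsf m=\frac{dx}{\pi(1+|x|^2)^2}.$$
So the functions with $\int\varphi\,d\mathsf m=0$ and $\|\nabla\varphi\|\leq1$ form such a family. By Rellich's theorem, this family is relatively compact in $L^2(G\,dx)$. By duality, $u_n/\e_n\to K_{BS}*W$ strongly in $L^2$.

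Let $\Omega_n=\{|p_n-1|\leq\e_n^{1/2}\}$. Then $\int_{\Omega_n^c}G\,dx\lesssim\e_n$. Hence ${\bf1}_{\Omega_n^c}W_n\to0$ in $L^1$, and ${\bf1}_{\Omega_n}W_n\rightharpoonup W$ in $Y$. As $\log\Theta$ is a Lipschitz function of $\log y$,
$$\e_n^{-2}\int j_n\,dx=\frac{1+o(1)}2\int_{\Omega_n}\frac\sigma{g^2}W_n^2\,dx+\e_n^{-2}\int_{\Omega_n^c}j_n\,dx.$$
This gives (a). Under the assumption of (b), ${\bf1}_{\Omega_n}W_n$ converges strongly in $L^2(\sigma g^{-2}dx)$, and so in $L^1$. Since $\|h_n^2\|_{L^1}\leq\e_n^2$, (b) follows.

In case (c), \eqref{ap.h} shows that $h_n/\e_n$ converges strongly in $L^2(\jx dx)$ and is bounded in $L^3$. Thus $W_n\to W$ in $Y$, and the integral over $\Omega_n^c$ tends to zero by \eqref{theta.2}.
\end{proof}

\subsubsection{End of the proof}
Suppose that the theorem fails for some $\eta>0$. Then there are $\alpha_n\to\infty$, admissible data $f_{0,n}$ with entropy $\e_n^2\to0$, and times $\tau_n\geq\eta$, such that
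\begin{equation}\label{eq.contra}
\big\|f_n(\tau_n)-e^{-\tau_n\cL}\bar f_{0,n}\big\|_{L^1}>\eta\,\e_n.
\end{equation}
By Jensen's inequality $H(\bar f_{0,n})\leq\e_n^2$. So \eqref{eq.ent} shows that both functions in \eqref{eq.contra} lie within $2\e_ne^{-\tau_n/2}$ of $G$ in $L^1$. Hence $(\tau_n)$ is bounded, and we may assume that $\tau_n\to\tau_*\geq\eta$.

The functions $W_n(\tau)=\widetilde w_n(\tau)/\e_n$ are bounded in $Y$. By Lemma \ref{lem.rad} and the Arzel\`a--Ascoli theorem, after extraction their radial parts converge weakly in $Y$, locally uniformly in $\tau\geq0$. The limit $V(\tau)$ satisfies the identity of Lemma \ref{lem.rad} with no error term. By truncation, this identity extends to polynomials in $|x|^2$. Testing against the radial polynomial eigenfunctions of $\Delta-\frac x2\cdot\nabla$, which are complete, we find $V(\tau)=e^{-\tau\cL}V(0)$. This semigroup is a contraction on $L^1$, and it is compact on $Y$ for $\tau>0$. Therefore
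\begin{equation}\label{eq.lin}
\e_n^{-1}\big(e^{-\tau_n\cL}\bar f_{0,n}-G\big)\to V(\tau_*)\quad\text{in }L^1.
\end{equation}

Fix a small $\vartheta>0$. By \eqref{eq.ent} and \eqref{est.vort}, there are times $\tau_n'\in[\tau_*-2\vartheta,\tau_*-\vartheta]$ at which
$$I(f_n)\leq C\e_n^2/\vartheta,\qquad\||x|(f_n)_\perp\|_{L^1}=o(\e_n).$$
Consider a subsequence along which $\tau_n'\to\tau'$ and $W_n(\tau_n')$ converges weakly. The limit is radial, so it equals $V(\tau')$. Lemmas \ref{lem.mono} and \ref{lem.limit}(c) then give
$$\limsup\e_n^{-2}\cA(f_n(\tau_n))\leq\sup_{|\tau'-\tau_*|\leq2\vartheta}\cQ(V(\tau'))+C\sqrt\vartheta.$$
Letting $\vartheta\to0$, we obtain
\begin{equation}\label{eq.upper}
\limsup\e_n^{-2}\cA(f_n(\tau_n))\leq\cQ(V(\tau_*)).
\end{equation}

Extract once more, so that $W_n(\tau_n)\rightharpoonup W\in Y_1$. The radial part of $W$ is $V(\tau_*)$, and so $\cQ(W)=\cQ(V(\tau_*))+\cQ(W_\perp)$. By Lemma \ref{lem.limit}(a) and \eqref{eq.upper}, $\cQ(W_\perp)\leq0$. Lemma \ref{lem.arnold} gives $W_\perp=0$. Now Lemma \ref{lem.limit}(b) shows that $(f_n(\tau_n)-G)/\e_n\to V(\tau_*)$ in $L^1$. Together with \eqref{eq.lin}, this contradicts \eqref{eq.contra}. \qed

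\subsection{Proof of Proposition \ref{prop.opt}}

(1) We use the time $t=\beta\tau$, and we put $t_0=\beta^{1/3}$. Fix a nonzero $\varphi\in C_0^\infty((1,2))$, and let
$$w^a(t)=\varphi(r)\cos\big(2\theta-2(t+t_0)\sigma(r)\big).$$
Then $(\p_t+\sigma\p_\theta)w^a=0$. For $0\leq t\leq t_0$ we have $\|\beta^{-1}\cL w^a\|_Y\lesssim t_0^{-1}$. One integration by parts in the formula for $\cK_2$ shows that the nonlocal term of $\Lambda w^a$ is also $O(t_0^{-1})$ in $Y$. The linearized semigroup is a contraction on $Y$. So the linearized solution with data $w^a(0)$ stays within $Ct/t_0$ of $w^a(t)$.

The norm $\||x|w^a(t)\|_{L^1}$ is a positive constant. Hence the same norm of the linearized solution is bounded below for $t\leq ct_0$, that is, for $\tau\leq c\beta^{-2/3}$. Take $f_0=G+\e w^a(0)$, for which $H_0\lesssim\e^2$. For fixed $\alpha$, the quotient $(f-G)/\e$ converges in $Y$ to the linearized solution as $\e\to0$, locally uniformly in time. This proves the claim.

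(2) We use a locally radial rotating flow. Work with \eqref{eq.NS}, with $R_0=\Gamma=1$ and $\nu=1/\alpha$. For small $\rho$, let $F_0$ be a smooth positive radial function of integral one. We choose it equal to a constant $2\Omega$ for $|x|\leq3\rho$, equal to $G$ for $|x|\geq4\rho$, and such that $|F_0-G|\lesssim\rho^2$. Let $b_0\neq0$ be smooth and radial, with zero integral and support in $\{|x|\leq\rho/2\}$. Put $z(t)=\rho(\cos\Omega t,\sin\Omega t)$ and $f_0=F_0+b_0(\cdot-z(0))$. If $\rho$ and $b_0$ are small, then $f_0$ is admissible and $H_0\leq\e^2$. Constants may now depend on $f_0$.

Let $F=e^{\nu t\Delta}F_0$ and $b=(e^{\nu t\Delta}b_0)(\cdot-z(t))$, with velocities $v^F$ and $v^b$. The function $F+b$ solves \eqref{eq.NS} up to the error
$$\dv\big((v^F-\Omega x^\perp)\,b+(F-2\Omega)\,v^b\big).$$
For $\nu t\leq1$, the field in parentheses is $O(e^{-c/\nu t})$ in $L^2$. Indeed, the first factor of each product is that small for $|x|\leq2\rho$. The second factor is that small, with Gaussian decay, for $|x|\geq2\rho$, because $b$ is radial about $z(t)$ and has zero integral. The energy estimate gives
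$$\|K_{BS}*(\omega-F-b)\|\leq Ct\,e^{Ct-c/\nu t}.$$
This tends to zero as $\nu\to0$, uniformly for $t\leq c_1\nu^{-1/2}$, if $c_1$ is small. On that interval, $F+b$ approaches a rigid rotation of $f_0$. The function $f_0$ is not radial, and its velocity has a nonzero radial component. So the integrands in \eqref{est.vort} and \eqref{est.vel} are bounded below on an interval of $\tau$ of length $c\alpha^{-1/2}$. \qed

\section{Appendix}

\subsection{The function $\sigma$}\label{sec.sigma}

Direct differentiation gives
\begin{equation}\label{sigma.1}
(r^3\sigma')'=-r^3g^2,\qquad\text{that is,}\qquad\p_s^2\sigma+2\p_s\sigma=-r^2g^2.
\end{equation}
Hence $-\sigma'\simeq r\jr^{-4}$, $|r\sigma''|\lesssim|\sigma'|$, and $r^3\sigma'\to-8$ as $r\to\infty$. Also
\begin{equation}\label{sigma.2}
1-\sigma\leq\frac{r^2}8,\qquad1-\sigma\geq\frac{r^2}{16}\ \text{ for }r\leq2,\qquad r^2g^2\leq3.1\,\sigma.
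\end{equation}
For the last inequality, put $z=r^2/4$. Then $4\sigma/(r^2g^2)=(e^z-1)/z^2\geq\frac1z+\frac12+\frac z6>1.3$. The change of variable $y=\sigma(r)$ gives, for $\Im c>0$,
\begin{equation}\label{sigma.3}
\int_0^\infty\frac{\jr^{-4}\,rdr}{|\sigma-c|^2}\lesssim\frac1{\Im c}.
\end{equation}

\subsection{Cauchy integrals}

\begin{lem}
Uniformly in $\Im c>0$, $\delta>0$ and $k\geq1$,
\begin{align}
\label{cauchy.1}\Big|\int\frac{g\,\varphi\zeta}{\sigma-c}\,rdr\Big|&\lesssim\|\varphi\|_{(1)}\|\zeta\|_{(1)},\\
\label{cauchy.2}\Big|\int\frac{g^2|\psi|^2}{\sigma-c}\,rdr\Big|&\lesssim\|\psi\|_{(1)}^{3/2}\,\|\psi/r\|^{1/2},\\
\label{cauchy.3}\int_\R\Big\|\frac{\jr^2F}{\sigma-a-i\delta}\Big\|_{(k)'}^2da&\lesssim k^{-1}\|g^{-1/2}F\|^2.
\end{align}
\end{lem}

\begin{proof}
The map $\xi\mapsto\int\xi(y)(y-a-i\delta)^{-1}dy$ is a Fourier multiplier bounded by $2\pi$. Hence it is bounded on $L^2(\R)$, and
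$$\Big|\int\frac{\xi(y)}{y-c}\,dy\Big|\lesssim\|\xi\|_{L^2}^{1/2}\|\xi'\|_{L^2}^{1/2}.$$
We use a partition of unity in $s$, adapted to the intervals $J_n=[n-1,n+1]$, and the variable $y=\sigma$. On each $J_n$, $|\p_s\sigma|$ varies by a bounded factor. So the product $\|\xi\|_{L^2}\|\xi'\|_{L^2}$ is the same in the variables $y$ and $s$, up to a constant. The function $gr^2/\p_s\sigma$ and its derivative in $s$ are bounded. Therefore
$$\Big|\int\frac{g\,\xi}{\sigma-c}\,rdr\Big|\lesssim\sum_n\|\xi\|_{H^1(J_n)}.$$
Take $\xi=\varphi\zeta$ or $\xi=g|\psi|^2$, and use $\|\zeta\|_{L^\infty(J_n)}^2\lesssim\|\zeta\|_{L^2(J_n)}\|\zeta\|_{H^1(J_n)}$. This gives \eqref{cauchy.1} and \eqref{cauchy.2}.

The formula for $\cK_k$ shows that, for any function $\xi$,
$$\|\xi\|_{(k)'}^2=\int_0^\infty\Big|\int_y^\infty\Big(\frac yr\Big)^k\xi(r)\,rdr\Big|^2\frac{dy}y.$$
By the $L^2$ bound above, the left side of \eqref{cauchy.3} is at most
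$$C\int_0^\infty\!\!\int_y^\infty\Big(\frac yr\Big)^{2k}\jr^4|F|^2\frac r{|\sigma'|}\,rdr\,\frac{dy}y\lesssim k^{-1}\|\jr^4F\|^2.\qedhere$$
\end{proof}

\subsection{Arnold's quadratic form}

The following fact is known \cite{LWZ,GS}. We include its short proof.

\begin{lem}\label{lem.arnold}
If $W\in Y_1$, $\overline W=0$ and $W\neq0$, then $\cQ(W)>0$.
\end{lem}

\begin{proof}
Let $e(r)=rg^2$. By \eqref{sigma.1}, $\cK_1e=r\sigma$. Denote by $\cK_1(r,y)>0$ the kernel of $\cK_1$. For any $\xi$,
$$\int\frac\sigma{g^2}|\xi|^2rdr-\langle\cK_1\xi,\xi\rangle=\frac12\iint\cK_1(r,y)\,e(r)e(y)\Big|\frac\xi e(r)-\frac\xi e(y)\Big|^2rdr\,ydy.$$
This is positive unless $\xi$ is a multiple of $e$. For $\xi=W_{\pm1}$, the condition $\int xW\,dx=0$ forces that multiple to be zero. For $k\geq2$, we have $\langle\cK_k\xi,\xi\rangle\leq k^{-1}\langle\cK_1|\xi|,|\xi|\rangle\leq\frac12\int\sigma g^{-2}|\xi|^2rdr$.
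\end{proof}

\subsection{Some inequalities for the entropy}

Let ${\mathcal E}(p)=p\log p-p+1$, so that $H=\int G\,{\mathcal E}(p)\,dx$.

\begin{lem}
For $y\geq0$ and $L\geq4$, we have the pointwise bounds
\begin{gather}
\label{eq.young}(\sqrt p-1)^2y\leq L\,{\mathcal E}(p)+e^{2y-L},\\
\label{theta.1}f|x|^2\big(\Theta(f)-\Theta(G)\big)^2\lesssim G\,{\mathcal E}(p),\\
\label{theta.2}j\lesssim h^2\big(\jx+|h|\big).
\end{gather}
\end{lem}

\begin{proof}
Inequality \eqref{eq.young} is clear if $y\leq L$. Let $y>L$. If $p\leq e^{y/2}$, the left side is at most $e^y\leq e^{2y-L}$. If $p>e^{y/2}$, it is at most $2p\log p\leq4{\mathcal E}(p)$.

Write $4\pi\Theta(e^{-z}/4\pi)=\Sigma(z)$. Thus $\Sigma(z)=(1-e^{-z})/z$ for $z>0$, and $\Sigma(z)=1$ for $z\leq0$. The function $\Sigma$ is bounded, and $|\Sigma'(z)|\lesssim(1+|z|)^{-2}$. Put $z_0=|x|^2/4$ and $d=\log p$. Treating separately the cases $|d|\leq z_0/2$ and $|d|>z_0/2$, we find
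$$z_0\,|\Sigma(z_0-d)-\Sigma(z_0)|^2\lesssim\min(|d|,d^2).$$
Since $p\min(|\log p|,\log^2p)\lesssim{\mathcal E}(p)$, this proves \eqref{theta.1}.

If $p\leq2$, then $j\leq G\,{\mathcal E}(p)\lesssim h^2$. If $p\geq2$, then $f\lesssim h^2$ and
$$j\leq f\int_G^f\Theta(y)\frac{dy}y\lesssim f\big(\log(2+|x|)+\log(2+f)\big).$$
This proves \eqref{theta.2}.
\end{proof}

\end{document}
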